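\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fN}{\mathfrak{N}_\mu}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Linking numbers as complete invariants]{On linking numbers as complete invariants of generic 3D volume-preserving flows}
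\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The helicity of a divergence-free vector field on a homology 3-sphere is the average linking number of its orbits. We prove that, before averaging, linking numbers contain the whole topology of a typical field. If a bijection between the periodic orbits of two $C^1$-generic non-vanishing volume-preserving fields preserves pairwise linking numbers, then it is induced by a homeomorphism that takes all orbits to orbits. If the bijection also preserves actions, the homeomorphism preserves flux. It follows that countably many $C^1$-continuous Casimirs determine a generic field up to sign and flux-preserving homeomorphism. No hyperbolicity is assumed, and the results hold on the three-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected 3-manifold, oriented by a smooth volume form $\mu$. Volume-preserving diffeomorphisms act by pushforward on the exact divergence-free vector fields of $M$, and the orbits of this action are called coadjoint orbits. The vorticity of an ideal fluid and the magnetic field of a perfectly conducting plasma move inside such orbits. Every invariant functional, or \emph{Casimir}, is therefore a conservation law. Arnold and Khesin proposed to regard a non-vanishing exact field as a diffuse link and to classify the invariants of these objects \cite[Sections I.9 and VI.3]{AK}.

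The basic invariant is the helicity
\[
\mathcal H(X)=\int_M\alpha\wedge d\alpha,\qquad d\alpha=\iota_X\mu .
\]
On a homology sphere it is the average asymptotic linking number of the orbits \cite{Ar}. Every Casimir with a sufficiently regular derivative is a function of helicity \cite{Ku,EPT,KPY}. Cardona, Chaidez and Torres de Lizaur \cite{CCT} asked how badly this uniqueness fails for more general functionals. They proved that on an integral homology sphere, in any $C^1$-open set of non-vanishing fields of given helicity, either the Ruelle invariant or the topological entropy is continuous and non-constant. This produces invariants beyond helicity, but leaves open how much of a field can be recovered from its invariants.

\subsection{Main results}
We study the classification problem itself.

\begin{question}
Is there a natural list of invariants that determines a typical diffuse link?
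\end{question}

We show that linking numbers suffice, provided that one does not average them. Let $\fN(M)$ be the Baire space of nowhere vanishing divergence-free $C^1$ vector fields, with the $C^1$-topology. Let $\Per(X)$ be the set of simple periodic orbits of $X$, oriented by the flow. On a homology sphere, distinct orbits $c,c'$ have a linking number $\lk(c,c')$, and each orbit has an \emph{action} $\cA(c)=\int_c\alpha$. An \emph{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits. It \emph{preserves flux} if the maps it induces between transverse disks preserve the area defined by $\iota_X\mu$.

\begin{mainthm}\label{thm:main}
For every integral homology sphere $(M,\mu)$ there is a residual set $\cR(M)\subset\fN(M)$ with the following property. Let $X\in\cR(M)$ and $Y\in\cR(M')$, and let $b:\Per(X)\to\Per(Y)$ be a bijection with
\[
\lk(bc,bc')=\lk(c,c')\qquad\text{for all }c\neq c'.
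\]
\begin{enumerate}
\item There is an orientation-preserving orbit equivalence $h:M\to M'$, from $X$ to $Y$ or to $-Y$, such that $h(c)=bc$ for every $c\in\Per(X)$.
\item If $b$ also preserves actions, then $h$ preserves flux.
\end{enumerate}
\end{mainthm}

Conversely, an orientation-preserving orbit equivalence preserves linking numbers, and so does the change $X\mapsto-X$. Thus the integer matrix $(\lk(c,c'))$, up to relabelling, is a complete topological invariant of a generic field up to sign. It determines the knot type of every periodic orbit, and even the manifold $M$. Flux-preserving orbit equivalence is the notion of isomorphism used by Edtmair and Seyfaddini for $C^0$ Hamiltonian structures \cite{ES}.

Our second result answers the question of \cite{CCT} in a strong form: continuous Casimirs recover the whole diffuse link.

\begin{mainthm}\label{thm:casimirs}
Let $M$ be an integral homology sphere. There is a countable family of continuous Casimirs $J_\pi:\fN(M)\to\R$ with the following property. If $X,Y\in\cR(M)$ and $J_\pi(X)=J_\pi(Y)$ for all $\pi$, then there is a flux-preserving orbit equivalence from $X$ to $Y$ or to $-Y$.
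\end{mainthm}

\begin{remark}
The closest earlier results concern hyperbolic flows. Barthelm\'e, Frankel and Mann \cite{BFM} classified transitive pseudo-Anosov flows by the free homotopy classes of their periodic orbits, together with certain signs. Averages of linking numbers of periodic orbits were studied by Contreras \cite{Co} and by Coles and Sharp \cite{CS}, and Marty \cite{Ma} used the linking form of an Anosov flow to recognize Reeb flows. On $S^3$ there are no Anosov flows and free homotopy carries no information. Theorem \ref{thm:main} also contrasts with the theorem of Foreman and Weiss \cite{FW} that no generic class of measure-preserving transformations can be classified by countable structures.
\end{remark}

\begin{remark}
Some hypothesis on the fields is necessary. The flows $(e^{it}z_1,e^{iat}z_2)$ on $S^3$, with $a>0$ irrational, all have two periodic orbits with linking number one. The set $\cR(M)$ is explicit (Definition \ref{def:web}) and invariant under scaling, so it is also residual in each non-zero level set of helicity. It contains no field with a KAM torus. We make no claim about $C^\infty$-generic fields, about the level set of zero helicity, or about the time parametrization of the orbits.
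\end{remark}

The proof of Theorem \ref{thm:main} has two parts. Fix a hyperbolic periodic orbit. From the linking matrix we read off its homoclinic orbits, the order in which they lie on its stable and unstable manifolds, and the signs of the crossings. This recovers the homoclinic tangle as a combinatorial object. To recover the flow, the tangle has to cut transverse disks into arbitrarily small pieces. That is much stronger than density of the invariant manifolds, and it is the content of the following perturbation theorem.

\begin{mainthm}\label{thm:web}
Let $M$ be any closed 3-manifold. For a residual set of fields in $\fN(M)$, every point of $M$ is surrounded, in a transverse disk, by arbitrarily small Jordan curves made of arcs of stable and unstable manifolds of hyperbolic periodic orbits.
\end{mainthm}

The proof of Theorem \ref{thm:web} borrows the idea of topological towers from Bonatti and Crovisier \cite{BC}, and the idea of creating large derivatives by a conjugation from Bonatti, Crovisier and Wilkinson \cite{BCW}. The property it establishes is related to Kato's continuum-wise expansivity \cite{Ka}, which is generic in certain open sets of surface diffeomorphisms \cite{ACC}. In the reconstruction we adapt Fried's pairs of pants \cite{Fr2} and use the theory of cross-sections of Schwartzman and Fried \cite{Sc,Fr1}.

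\subsection*{Organization of the paper}
Section \ref{sec:back} introduces the class of fields and recalls facts about linking and cross-sections. Section \ref{sec:pert} proves Theorem \ref{thm:web}, with one construction deferred to Appendix \ref{app}. Section \ref{sec:homo} computes linking numbers near homoclinic orbits. Theorem \ref{thm:main} is proved in Section \ref{sec:rec} and Theorem \ref{thm:casimirs} in Section \ref{sec:cas}. The last three sections use only the statement of Theorem \ref{thm:web}.

\section{Background}\label{sec:back}

\subsection{Webbed fields}
We write $\phi^t=\phi_X^t$ for the flow of $X\in\fN(M)$ and $T(c)$ for the period of $c\in\Per(X)$. The length of an orbit segment is its duration. A \emph{transversal} is an embedded disk transverse to $X$, with the area form $\omega=\iota_X\mu$. An orbit segment joining two transversals determines a germ of area-preserving map, its \emph{holonomy}.

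A \emph{stable arc} is a compact arc in which a transversal meets the stable manifold of a hyperbolic periodic orbit. Unstable arcs are defined in the same way. A \emph{polygon} is a Jordan curve in a transversal made of finitely many arcs, alternately stable and unstable, that meet transversally. It \emph{surrounds} the points of the open disk it bounds.

\begin{definition}\label{def:web}
A field $X\in\fN(M)$ is \emph{webbed} if the following hold.
\begin{enumerate}
\item[(W1)] It is Kupka--Smale: no multiplier of a periodic orbit is a root of unity, and stable and unstable manifolds meet transversally.
\item[(W2)] For any hyperbolic orbits $c,c'$, possibly equal, $W^u(c)\cap W^s(c')$ contains a non-periodic orbit.
\item[(W3)] Every point is surrounded by arbitrarily small polygons.
\end{enumerate}
We let $\cR(M)$ be the set of webbed fields.
\end{definition}

Property (W1) is generic, both among $C^1$ fields and among smooth fields \cite{Ro} (see also \cite[Section 3.2]{CCT}), and smooth fields are dense in $\fN(M)$ \cite{Zu}. Property (W2) is also known to be generic. Indeed, a $C^1$-generic divergence-free field is transitive \cite{Be}. For a transitive field, the conservative connecting lemma \cite{WX} joins $W^u(c)$ to $W^s(c')$ by an arbitrarily $C^1$-small perturbation. The connection can be made transverse, and then it persists. (This standard argument is written out for Hamiltonian flows in \cite{BFRV}.) Theorem \ref{thm:web} gives (W3), so $\cR(M)$ is residual.

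\subsection{Linking numbers and cross-sections}
Let $M$ be an integral homology sphere. A \emph{cycle} $z$ is a finite integer combination of periodic orbits, with support $|z|$. Let $\bar M_z$ be the compact manifold obtained by replacing each orbit in $|z|$ by its torus of normal directions. The flow extends continuously to $\bar M_z$. Choose a continuous map $\Theta_z:\bar M_z\to\R/\Z$, of class $C^1$ on $M\setminus|z|$, whose degree on each loop $\ell$ in $M\setminus|z|$ is $\lk(z,\ell)$. Let $\Theta_z(p,t)\in\R$ be its increment along $\phi^{[0,t]}(p)$.

On the torus over $c\subset|z|$, the ratio $\Theta_z(p,t)/t$ converges uniformly to a constant, which we denote $\lk(z,c)/T(c)$. This is consistent with linearity in $z$, and defines $\lk(c,c)$ as the rotation number of $c$ in the Seifert framing. Under (W1), $\lk(c,c)$ is an integer if the multipliers are positive, lies in $\frac12+\Z$ if they are negative, and is irrational if $c$ is elliptic.

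Suppose that the periodic orbits $c_n$ spend a proportion of their time tending to $1$ in each neighborhood of $c$. The uniform convergence above gives
\begin{equation}\label{eq:rot}
\lk(z,c_n)/T(c_n)\longrightarrow\lk(z,c)/T(c)\qquad\text{for every cycle }z .
\end{equation}

We call $z$ \emph{positive} if the mean growth rate of $\Theta_z(p,t)$ is positive for every ergodic measure on $\bar M_z$. The next lemma is the argument of Schwartzman and Fried \cite{Sc,Fr1}.

\begin{lemma}\label{lem:section}
Let $z$ be a positive cycle with coprime coefficients. There is a $C^1$ map $\Theta:M\setminus|z|\to\R/\Z$, homotopic to $\Theta_z$, whose derivative along $X$ lies between two positive constants. The cross-section $\Sigma=\Theta^{-1}(0)$ is a connected closed surface $\hat\Sigma$ minus finitely many punctures, and each puncture is asymptotic to one orbit of $|z|$.
\end{lemma}

\begin{proof}
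Weak compactness of measures gives a $T$ with $\Theta_z(\cdot,T)>0$ on $\bar M_z$. The map
\[
\Theta(p)=\Theta_z(p)+\frac1T\int_0^T\Theta_z(p,t)\,dt
\]
has derivative $\Theta_z(p,T)/T$ along the flow. Its degrees on the meridians of $|z|$ are coprime, so $\Sigma$ is connected. The associated infinite cyclic cover of $\bar M_z$ retracts along the flow onto a compact set, and its interior is $\Sigma\times\R$. Hence $\pi_1(\Sigma)$ is finitely generated. The last claim holds because $\Sigma$ is closed in $M\setminus|z|$.
\end{proof}

\section{Perturbations that create small polygons}\label{sec:pert}

In this section $M$ is arbitrary. We first arrange that the holonomy between successive visits to a family of transversals has large norm. We then insert many tiny twists, which turn every expanded segment away from the directions that are about to be contracted. This produces stable and unstable arcs near every point.

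\subsection{Three tools}\label{ss:tools}
Fix a Riemannian metric. We give the normal planes $TM/X$ the induced conformal structure and the area form $\omega$.

\step{Plugs.} Let $X$ be smooth, let $p$ lie in a transversal $D$ with Darboux coordinates, and let $\phi^I(p)$ be an embedded segment. Near it, use coordinates $(q,t)$, where $q\in D$ labels the orbit, and $t$ agrees with flow time on the segment and has level sets orthogonal to it. Given $G\in C^\infty_c(\R^2)$ and $\chi\in C_c^\infty(I)$, put $G_\rho(q)=\rho^2G((q-p)/\rho)$. Adding $\pm\chi(t)\,dG_\rho\wedge dt$ to $\omega$ gives a divergence-free field $Y$ whose orbits follow the Hamiltonian flow of $\chi(t)G_\rho$. Both $Y-X$ and its $t$-derivative are $O(\rho)$. Its transverse derivative is conjugated by the linear holonomy $A_t$ from the coordinate plane at $p$ to the normal plane at $\phi^t(p)$. Hence
\begin{equation}\label{eq:plug}
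\|Y-X\|_{C^1}\le C\,\|D^2G\|_{C^0}\,\sup_t|\chi(t)|\,\|A_t\|^2+o(1)\qquad\text{as }\rho\to0,
\end{equation}
where $C$ is uniform in a neighborhood of $X$.

\step{General position.} Suppose that we choose, one after another, finitely many compact piecewise smooth curves in transversals. After an arbitrarily small translation of each, \emph{no orbit meets three of them}. Indeed, assume inductively that this holds and that only countably many orbits meet two of the curves. The orbits through the old curves trace countably many arcs on the new transversal. By Sard's theorem, almost every translate of the new curve meets these arcs in a countable set and misses the countably many double orbits.

\step{Standard orbits.} A periodic orbit is \emph{standard} in a tube $N$ if its return map there has the following form, in a Darboux coordinate $v\in\mathbb C$. It is the time-one map of $\fh=\mathrm{const}\cdot\operatorname{Im}v^q$, with $q\ge2$, composed with a rotation preserving $\fh$. The set $\{\fh=0\}$ consists of the orbit and of incoming and outgoing separatrices. The function $\operatorname{Re}v^q$ is strictly monotone along all other orbits. So a half-orbit in $N$ converges to the periodic orbit along a separatrix. Also, a segment in $N$ can be outside a given neighborhood of the periodic orbit only within a bounded time of its two ends.

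Consider segments in $N$ whose lengths tend to infinity and whose ends converge to points $y^-,y^+$ off the periodic orbit. These points lie on an incoming and an outgoing separatrix. Near them use the Darboux coordinates $(\fh,\tau)$, where $\tau$ is time for the Hamiltonian flow. The holonomies along our segments are
\begin{equation}\label{eq:pass}
(\fh,\tau)\longmapsto(\fh,\ \tau+\mathrm{const}-\mathcal T(\fh)),\qquad |\mathcal T'(\fh)|\to\infty\ \text{ as }\fh\to0 .
\end{equation}
Here $\mathcal T$ is the transit time. Up to a smooth function it is a multiple of $\log|\fh|$ if $q=2$, and of $|\fh|^{2/q-1}$ if $q>2$. In particular the norms of the linear holonomies tend to infinity. Their most contracted directions at $y^-$, and those of their inverses at $y^+$, converge to the separatrices.

\subsection{Transversals with large holonomy}
The following proposition is proved in Appendix \ref{app}.

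\begin{prop}\label{prop:sections}
There is a universal constant $k$ with the following property. Let $X\in\fN(M)$ be smooth and let $\eta,\delta,A>0$. Then there exist:
\begin{itemize}
\item a smooth field $X_1$ that is $\eta$-close to $X$ in $\fN(M)$;
\item finitely many periodic orbits of $X_1$, called \emph{short}, which are standard in a closed tube $N$; each point of $N$ lies inside a circle of diameter less than $\delta$, in a transversal, that misses $N$;
\item disjoint compact transversals $S_j$ missing the short orbits, with Darboux coordinates that distort the normal metric by a factor at most $2$, and compact sets $C_j\subset\Int S_j$.
\end{itemize}
Put $S=\bigcup S_j$ and $C=\bigcup C_j$. Call a non-trivial orbit segment \emph{direct} if its ends lie in $S$ and its interior misses $\Int C$. Then, for some $L_0$:
\begin{enumerate}
\item[(a)] direct segments have length greater than $2$, and their linear holonomies have norm at least $A$ in the given coordinates;
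\item[(b)] a direct segment meets $S$ at most $k$ times;
\item[(c)] a segment that misses $\Int C$ and is longer than $L_0$ lies in $N$;
\item[(d)] each point outside $\Int N$ lies on a segment of length at most $L_0$ that meets $\Int C$ at least nine times and meets no $S_j$ twice.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:web}}
Fix a smooth $X$ and small $\eta,\delta>0$.

\step{Step 1: The twist and the constants.} Put $m=2k+2$, and fix $m+1$ disjoint concentric annuli in $\{0.45\le r\le0.48\}\subset\R^2$. For $0<\kappa<1/(100m)$, let $\cW$ be a twist map supported in $\{r\le0.49\}$ that rotates these annuli rigidly by $0,\kappa,\dots,m\kappa$. It is generated by a radial Hamiltonian of $C^2$-norm $O(\kappa)$. By \eqref{eq:plug} we can fix $\kappa$ so that, in any field near $X$, small copies of $\cW$ can be inserted within unit time by plugs of $C^1$-norm less than $\eta$.

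The widest strip missing the triangular lattice of side $1$ has width $\sqrt3/2<0.88$. By compactness there is an $H$ such that every segment of length $H$ passes within $0.44$ of a lattice point at distance at least $2$ from its ends. The segment therefore contains, in each annulus about that point, a subsegment of universal length $c_0$ whose $c_0$-neighborhood lies in the annulus.

Below we take $\varepsilon$ small and then $A$ large, in terms of $\kappa$ and universal constants only. Apply Proposition \ref{prop:sections} with this $A$.

\step{Step 2: The perturbation.} For $y\in S$, follow each direct segment with an end at $y$ away from $y$, forward or backward in time. Let $E(y)$ be the set of the most contracted directions of the resulting linear holonomies. A limit of direct segments of bounded length is direct, and long direct segments are described by (c) and \eqref{eq:pass}. So by (b), as $y\to y_0$ the sets $E(y)$ accumulate on at most $m$ directions. Hence there is $r_0>0$ such that, for each $y$, the set
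\[
E^*(y)=\bigcup_{|y'-y|<r_0}E(y')
\]
is covered by $m$ intervals of length $\kappa/10$.

Cover $C$ by the interiors of congruent squares in $\Int S$, of diameter less than $r_0$, centered on a grid, so that each point lies in at most a universal number $k'$ of them. Rotate each square so that its sides make an angle at least $\theta=1/(2m)$ with $E^*$ of its center. After small translations, no orbit meets the boundaries of three squares. Let $P$ be the union of the squares. A visit of an orbit to $P$ is \emph{inner} if it lies in the interior of some square.

For small $w$, draw in each $S_j$ a triangular lattice of side $w$. Around each lattice point in $P$ take the disk of radius $w/2$, and insert a rescaled copy of $\cW$ in the unit time that follows. By (a) these plugs are disjoint. The resulting field $Y_w$ is $2\eta$-close to $X$, and $Y_w\to X_1$ uniformly as $w\to0$. Its orbits follow those of $X_1$, except that they are moved by $\cW$ at each visit to one of these \emph{twisted disks}. We speak of the \emph{incoming} and \emph{outgoing} position at a visit.

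A \emph{tile} is a rectangle of size $c_0w\times\varepsilon c_0w$, in outgoing position, that lies in an annulus of a twisted disk with center $y$, and whose long side makes an angle at least $\kappa/3$ with $E^*(y)$. Among $m+1$ directions spaced by $\kappa$, at least one satisfies this condition. Step 1 therefore gives the following.
\begin{itemize}
\item[$(*)$] If a segment $\sigma$ of length $Hw$ has its $w$-neighborhood in $P$, there is a tile $R'$ such that the long axis of $\cW^{-1}(R')$ lies in $\sigma$, at distance at least $w$ from its ends.
\end{itemize}

\step{Step 3: Every tile is crossed by a stable arc.} We measure slopes in a tile from its long side. A \emph{horizontal curve} is a $C^1$ graph over the whole long side with slope at most $\varepsilon$. Write $R\Rightarrow R'$ if some holonomy $F$ of $Y_w$, defined on a strip joining the long sides of $R$, has two properties. It maps a subarc of each horizontal curve of $R$ onto a horizontal curve of $R'$. Its derivative maps vectors of slope at most $\varepsilon$ to vectors of slope at most $\varepsilon/10$ that are at least ten times longer.

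We claim that, for small $w$, each tile $R$ admits a tile $R'$ such that $R\Rightarrow R''$ for all tiles $R''$ within distance $\varepsilon c_0w/100$ of $R'$. It suffices to prove this along a sequence $w\to0$ for which the tiles $R=R_w$ converge to a point $y\in P$ and their long sides to a unit vector $u$. Parametrize $R_w$ affinely by $[0,1]^2$, with the first coordinate along the long side.

Let $y_1,y_2,\dots$ be the visits to $P$ of the forward $X_1$-orbit of $y$, up to and including the first inner one. The segment from $y$ to $y_j$ is direct, so there are at most $k$ of them. Its linear holonomy $L_j$ satisfies $|L_ju|\ge\kappa\|L_j\|/4$, and $L_ju$ makes an angle at most $4/(\kappa A^2)$ with a direction in $E(y_j)$. Up to an error $o(w)$, the holonomy of $X_1$ thus maps $R_w$ onto a parallelogram around a segment $\sigma_j$, with
\[
|\sigma_j|\ge\frac{\kappa A}{4}\,c_0w,\qquad \text{thickness}\le\frac{4}{\kappa A}\,\varepsilon c_0w .
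\]
The short sides of $R_w$ have images of length at most $(4\varepsilon/\kappa)|\sigma_j|$. Vectors of slope at most $\varepsilon$ are expanded by at least $\kappa A/5$, and their images make an angle at most $25\varepsilon/(\kappa A)^2$ with $\sigma_j$.

Put $\nu=1/(40k')$, take $\varepsilon\le\kappa\nu^{k+2}/100$, and let $I_0=[0,1]$. Suppose that $I_{j-1}$ is an interval of length at least $\nu^{j-1}$, and that the orbits from $I_{j-1}\times[0,1]$ meet no twisted disk before reaching $y_j$. Let $\sigma_j'$ be the part of $\sigma_j$ over the middle third of $I_{j-1}$. There are two cases.
\begin{enumerate}
\item[(i)] The segment $\sigma_j'$ contains a segment of length $Hw$ whose $2w$-neighborhood lies in a square. Then $(*)$ provides $R'$, and for large $A$ the estimates above prove the claim. This case occurs if $y_j$ is inner.
\item[(ii)] It does not. The sides of the squares containing $y_j$ make angles at least $\theta/2$ with $\sigma_j$. So the part of $\sigma_j'$ within $2w$ of one such square is an interval of length at most $(H+40/\theta)w$. For large $A$ these intervals, at most $k'$ in number, fill less than half of $\sigma'_j$. Take the longest remaining interval, and let $I_j$ parametrize its middle third. Then $|I_j|\ge\nu^j$, and the orbits from $I_j\times[0,1]$ miss the twisted disks at $y_j$.
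\end{enumerate}

This proves the claim unless the forward orbit of $y$ has no inner visit. In that case, by (c), it lies on an incoming separatrix, and we are left with a strip $I\times[0,1]$ whose orbits reach the short orbit undisturbed. The separatrix direction is a limit of directions in $E^*(y)$, so $u$ makes an angle at least $\kappa/3$ with it. Shrinking $I$, we may assume that $\fh\ne0$ on the strip. Along a subsequence, the orbit of the center of the strip then passes near a point $y^+$ of an outgoing separatrix. We take $y^+$ so near the short orbit that its backward orbit misses $S$.

Fix a large $\Lambda$. By \eqref{eq:pass}, the points whose image has $\tau$-coordinate within $\Lambda w$ of that of the center form a substrip on which $\fh$ varies by $o(w)$. Every horizontal curve crosses this substrip, and is expanded on it by a factor tending to infinity. After rescaling by $1/w$, its image converges in $C^1$ to a segment of length $2\Lambda$ tangent to the separatrix. The forward orbit of $y^+$ leaves $N$, so it has an inner visit after at most $k$ other visits to $P$. At each of these visits the separatrix direction is a limit of directions in $E$, and so is transverse to the sides of the squares. The same induction, started from this segment with $\Lambda$ large, ends in case (i). The claim follows.

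For fixed $w$ the set of tiles is totally bounded. By the claim, every tile therefore starts a chain $R_0\Rightarrow R_1\Rightarrow\cdots$ that is eventually periodic. Since the holonomies preserve area, their inverses expand vectors of slope at least $\varepsilon$, and the Conley--Moser conditions hold \cite[Chapter III]{Mo}. The periodic part of the chain contains a hyperbolic periodic orbit, and the graph transform shows that its stable manifold joins the two long sides of every tile of the chain. The construction is symmetric in time, so the analogous statement holds for unstable arcs.

\step{Step 4: Enclosing the points outside $\Int N$.} Let $p_w\to p\notin\Int N$ as $w\to0$. The segment in (d) has at most two visits to $P$ that are not inner. So it has three consecutive visits $y_-,y,y_+$ that are all inner. Let $q$ be the outgoing position near $y$ of the $Y_w$-orbit of $p_w$. Let $\lambda\ge A$ be the norm of the linear holonomy from $y$ to $y_+$, and $e^s$ its most contracted direction.

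Take a segment $\sigma$ of length $Hw/\lambda$, perpendicular to $e^s$ and within $O(w)$ of $q$. Up to $o(w)$, its image near $y_+$ is a segment of length $Hw$. Apply $(*)$ and pull back the stable arc that crosses the tile. We obtain a stable arc in the strip $\sigma+\R e^s$ that extends to distance $\varepsilon c_0w\lambda/3\ge10Hw$ on both sides of $\sigma$. Thus there are two such long stable arcs, one on each side of the line $q+\R e^s$ and within $2Hw/A$ of it. In the same way, using $y_-$, we find a direction $e^u$ such that long unstable arcs, in incoming position, run within $2Hw/A$ of any given nearby line parallel to $e^u$.

On each side of $q$, and within distance $Hw$, the line $q+\R e^s$ crosses all the annuli of a twisted disk. One of these annuli rotates $e^u$ to a direction making an angle at least $\kappa/3$ with $e^s$. For large $A$, a rotated unstable arc in this annulus crosses the thin strip that contains the two stable arcs. The four arcs separate $q$ from the boundary of the transversal, and their union has diameter $O(w)$. We transport them to $p_w$ by the flow, for a bounded time. Hence, for small $w$, every point outside $\Int N$ is enclosed by four arcs whose union is as small as we like.

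\step{Step 5: Conclusion.} A point of $N$ lies inside a circle of diameter less than $\delta$ that misses $N$. Cover this circle by finitely many of the enclosures of Step 4. Together their arcs enclose the point. All these separation properties persist under small changes of the point and of the field. By compactness, for every field near $Y_w$, every point is enclosed by finitely many stable and unstable arcs of total diameter $O(\delta)$. For a Kupka--Smale field these arcs form a finite graph, and a Jordan curve in the graph surrounds the point. Intersecting the resulting open dense sets over $\delta\to0$ with the Kupka--Smale fields proves the theorem.

Finally, these Jordan curves can be taken to be polygons. If one of them has no corner, we add a much smaller one around one of its points and take the outer boundary of the union. \qed

\section{Linking numbers of homoclinic orbits}\label{sec:homo}

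From now on $M$ is an integral homology sphere and $X$ is webbed.

\subsection{Marked homoclinic orbits}
A \emph{positive saddle} is a hyperbolic orbit $\gamma$ with positive multipliers. There are infinitely many, by (W2), (W3) and Smale's horseshoe theorem. On a transversal $D$ through $\gamma$, choose topological coordinates in which the return map is $f(u,s)=(2u,s/2)$. Each of $W^u(\gamma)\setminus\gamma$ and $W^s(\gamma)\setminus\gamma$ has two components, called branches. A \emph{quadrant} is a choice of one unstable and one stable branch. It is \emph{active} if these intersect. When working in one quadrant we take its branches to be the positive half-axes.

A homoclinic orbit $x$ in the quadrant passes through points $a^u=(2^\xi,0)$ and $a^s=(0,2^\zeta)$. The points of $(\xi,\zeta)+\Z^2$ are the \emph{addresses} of $x$. Addresses of distinct orbits differ in both coordinates. A \emph{mark} $p$ on $x$ is a class of addresses modulo $\Z(1,-1)$, and $p+n$ is the class of $(\xi,\zeta-n)$. For marks on distinct orbits we write $q\prec p$ if they belong to the same quadrant and have addresses with $\xi_q<\xi_p$ and $\zeta_q<\zeta_p$.

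Let $\hat p$ be the loop that goes from the origin to $a^u$ along the axis, then to $a^s$ along $x$, and back along the other axis. Up to homology in $W^u(\gamma)\cup W^s(\gamma)$ it depends only on the mark, and $\widehat{p+n}=\hat p+n\gamma$. This rule also defines $\hat p$ for addresses outside the chart.

\begin{lemma}\label{lem:quadrant}
In an active quadrant, the addresses are dense in $\R^2$, and every point of $M$ is surrounded by arbitrarily small polygons with sides in the two branches.
\end{lemma}

\begin{proof}
By the inclination lemma the unstable branch accumulates in $C^1$ on all of $W^u(\gamma)$. By (W2) it then accumulates on $W^u(c)$ for every hyperbolic $c$. The same holds for the stable branch. So every polygon is approximated by polygons with sides in the branches. An arc of one branch leaves a small polygon around any of its points through the other branch, so both coordinates of the addresses are dense. Finally, let $x$ and $y$ be homoclinic orbits. The homoclinic orbits that follow $x$, turn many times near $\gamma$ and then follow $y$ have addresses converging to $(\xi_x,\zeta_y)$.
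\end{proof}

Let $F$ be the holonomy along $x$ from $a^u$ to $a^s$. For large $n$, the Smale--Birkhoff theorem gives a unique fixed point $a_n$ of $F_n=f^n\circ F$ near $a^u$. It is hyperbolic, and we denote its orbit by $p_n$. Its multipliers have the sign of the crossing of the two branches along $x$, relative to their crossing at the origin.

\begin{lemma}\label{lem:formula}
For large $n$ there is a quadrilateral $Q(p,n)\subset D$, lying in the quadrant, such that
\[
p_n-\hat p-n\gamma\quad\text{is homologous to}\quad\epsilon\,\partial Q(p,n)
\]
in $W^u(\gamma)\cup W^s(\gamma)\cup W^s(p_n)$. The sign $\epsilon$ depends only on the quadrant. Hence, for periodic orbits $c\ne\gamma,p_n$,
\begin{equation}\label{eq:formula}
\lk(p_n,c)=\lk(\hat p,c)+n\lk(\gamma,c)+\epsilon\,\#\bigl(c\cap Q(p,n)\bigr).
\end{equation}
Moreover:
\begin{enumerate}
\item $Q(p,n)$ contains a neighborhood of the origin in the quadrant. For any neighborhood $U$ of the origin and all large $n$, some preimage $f^{-i}Q(p,n)$ lies in $U$.
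\item If $q$ is a mark on another homoclinic orbit of $\gamma$, then for large $n$ the orbit $q_n$ meets $Q(p,n)$ if and only if $q\prec p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local stable manifold of $a_n$ converges in $C^1$ to the stable arc of $\gamma$ through $a^u$. It therefore crosses the unstable axis at a point $e_n\to a^u$. Let $\sigma$ be the unstable arc from $a^u$ to $e_n$, followed by the stable arc from $e_n$ to $a_n$. Flowing $\sigma$ to $F_n(\sigma)$ sweeps out a strip in $W^u(\gamma)\cup W^s(p_n)$. This strip shows that $p_n-\hat p-n\gamma$ is homologous to the loop
\[
f^n(a^s)\to F_n(e_n)\to e_n\to0\to f^n(a^s).
\]
The first side is the unstable arc $F_n[a^u,e_n]$, the second is a stable arc of $a_n$, and the last two lie on the axes. By the inclination lemma, the loop bounds a thin quadrilateral $Q(p,n)$ that converges to the segment $[0,a^u]$. This gives \eqref{eq:formula} and (1).

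The second side shrinks to $a^u$, and the first is the image under $f^n$ of an arc shrinking to $a^s$. So in the coordinates $(\log_2u,\log_2s)$, up to $o(1)$, the quadrilateral is the region $(-\infty,\xi]\times(-\infty,\zeta-n]$. The points of $q_n$ near $[0,a^u]$ lie in the quadrant of $q$. Their coordinates are $(\xi_q-i,\zeta_q-n+i)+o(1)$ with $i\in\Z$. This gives (2).
\end{proof}

By (1), the last term of \eqref{eq:formula} vanishes for fixed $c$ and large $n$.

\subsection{Cycles that count crossings}

\begin{lemma}\label{lem:cycles}
Let $Z$ be a finite union of periodic orbits and of orbits homoclinic to them, and let $K$ be a compact set disjoint from $Z$. There are a cycle $z$ and a finite union $\cD$ of open transversals, with $K\subset\phi^{(-1,1)}(\cD)$, such that:
\begin{enumerate}
\item $\lk(z,\ell)=0$ for every loop $\ell$ close enough to $Z$;
\item $\lk(z,c)\ge\#(c\cap\cD)$ for every periodic orbit $c$ outside a finite set $\mathcal E$;
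\item $z$ is positive if $K=M$.
\end{enumerate}
The set $\mathcal E$ consists of hyperbolic orbits, contains $|z|$, and can be chosen to avoid $Z$ and any given finite set of orbits.
\end{lemma}

\begin{proof}
Choose a positive saddle $\gamma_1$ among the permitted orbits, and an active quadrant. Let $\cD$ be a finite union of small disks that miss $Z$ and are bounded by polygons in its branches. The invariant manifolds of $\gamma_1$ retract to $\gamma_1$. So in their union, the total boundary of $\cD$ is homologous to $\sum(-1)^i\hat p^i+a\gamma_1$, with one mark $p^i$ for each corner and equally many signs of each kind. Put
\[
z=\sum(-1)^i\bigl(p^i_{n_i}-n_i\gamma_1\bigr)+a\gamma_1,\qquad \mathcal E=\{\gamma_1,p^i_{n_i}\}.
\]
By Lemma \ref{lem:formula}, $z$ bounds a compact chain made of $\cD$, the quadrilaterals $\epsilon(-1)^iQ(p^i,n_i)$, and pieces of invariant manifolds of orbits in $\mathcal E$. We may replace each quadrilateral by a preimage under the return map.

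First choose the $n_i$ for the quadrilaterals with positive sign, so that these can be placed near $\gamma_1$ and off $Z$. Then choose the remaining $n_i$ so large that the quadrilaterals with negative sign can be placed inside all the others. The chain misses $Z$, which gives (1). Its transverse part is $\cD$ plus a region of non-negative multiplicity, which gives (2).

Let $K=M$, so that every segment of length $2$ meets $\cD$. An ergodic measure not carried by $\mathcal E$ gives zero mass to the chain and to the invariant manifolds of $\mathcal E$. Closing up long recurrent segments shows that its growth rate is at least $1/2$. An orbit $c\in\mathcal E$ has a homoclinic orbit, so \eqref{eq:rot} and (2) give $\lk(z,c)/T(c)\ge1/2$. This covers the remaining measures, including those on the boundary tori.
\end{proof}

Taking $K$ to be a point of a periodic orbit $c$, we see that $c$ has non-zero linking number with infinitely many periodic orbits.

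\begin{lemma}\label{lem:indep}
Let $p^1,\dots,p^r$ be marks on distinct homoclinic orbits $x^1,\dots,x^r$ of $\gamma$. The functions $\lk(\gamma,\cdot)$, $\lk(\hat p^1,\cdot),\dots,\lk(\hat p^r,\cdot)$ on $\Per(X)\setminus\{\gamma\}$ are linearly independent.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cycles} with $K$ a point of $x^1$ and $Z=\gamma\cup x^2\cup\dots\cup x^r$. The cycle $z$ has zero linking with $\gamma,\hat p^2,\dots,\hat p^r$. By \eqref{eq:formula}, $\lk(z,\hat p^1)=\lk(z,p^1_n)\ge1$ for large $n$. So no linear relation involves $\hat p^1$, and likewise none involves any $\hat p^i$. The function $\lk(\gamma,\cdot)$ is not zero.
\end{proof}

\section{Reconstruction of the flow}\label{sec:rec}

We now prove Theorem \ref{thm:main}. Let $X$ and $Y$ be webbed, and let $b$ preserve linking numbers. We extend $b$ linearly to cycles.

\subsection{The homoclinic tangle}

\begin{lemma}\label{lem:type}
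Let $c$ be a hyperbolic orbit of $X$. Let $c_n$ be the periodic orbits that follow a fixed homoclinic orbit once and then turn $n$ times near $c$. Then $bc_n$ spends a bounded time outside each neighborhood of $bc$. Moreover $\lk(bc,bc)=\lk(c,c)$, so $bc$ is hyperbolic with multipliers of the same sign as those of $c$.
\end{lemma}

\begin{proof}
Let $V$ be an open neighborhood of $bc$. Apply Lemma \ref{lem:cycles} to $Y$ with $Z=bc$ and $K=M'\setminus V$. The cycle $z'$ satisfies $\lk(z',bc)=0$, so
\[
\lk(z',bc_n)=\lk(b^{-1}z',c_n)=n\lk(b^{-1}z',c)+O(1)=O(1).
\]
By part (2) of that lemma, the time that $bc_n$ spends in $K$ is bounded. The periods of the $bc_n$ tend to infinity by (W1), so \eqref{eq:rot} applies in both manifolds. Choose $c'\neq c$ with $\lk(c',c)\ne0$. Then
\[
\frac{\lk(bc,bc)}{\lk(bc',bc)}=\lim\frac{\lk(bc,bc_n)}{\lk(bc',bc_n)}=\lim\frac{\lk(c,c_n)}{\lk(c',c_n)}=\frac{\lk(c,c)}{\lk(c',c)} .\qedhere
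\]
\end{proof}

Fix a positive saddle $\gamma$ of $X$. Then $\gamma'=b\gamma$ is a positive saddle of $Y$.

\begin{lemma}\label{lem:marks}
There is a bijection $p\mapsto p'$ between the marks of $\gamma$ and of $\gamma'$ such that $(p+n)'=p'+n$, $b(p_n)=p'_n$ for large $n$, and
\begin{equation}\label{eq:marks}
\lk(\hat p',bc)=\lk(\hat p,c)\qquad\text{for all }c\ne\gamma .
\end{equation}
It preserves the relation $\prec$, and it takes quadrants to quadrants.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:type}, every subsequence of $b(p_n)$ has a further subsequence that converges to the union of $\gamma'$ and $r\ge1$ homoclinic orbits, counted with repetition. Choose marks $q^1,\dots,q^r$ on them. Near this union, $b(p_n)$ is homologous to $\sum\hat q^i+m_n\gamma'$ for some integers $m_n$. So for each $c\neq\gamma$ and large $n$,
\[
\lk(\hat p,c)+n\lk(\gamma,c)=\sum\lk(\hat q^i,bc)+m_n\lk(\gamma,c).
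\]
Taking $c$ linked with $\gamma$, we see that $m_n-n$ is eventually constant. After changing one mark we may assume that $m_n=n$. Then $\lk(\hat p,\cdot)=\sum\lk(\hat q^i,b\,\cdot)$.

The same argument for $b^{-1}$ writes each $\lk(\hat q^i,b\,\cdot)$ as a non-empty sum of functions of marks of $\gamma$. Lemma \ref{lem:indep} forces $r=1$. Therefore $b(p_n)=q^1_n$ along the subsequence. By the same lemma, $p'=q^1$ is determined by \eqref{eq:marks}, so it does not depend on the subsequence. By symmetry, $p\mapsto p'$ is a bijection.

Now \eqref{eq:formula} gives $\#(q_n\cap Q(p,n))=\#(q_n'\cap Q(p',n))$ for large $n$. By Lemma \ref{lem:formula}(2), $\prec$ is preserved. Two marks on distinct orbits are in the same quadrant exactly when $q+j\prec p$ for some $j$.
\end{proof}

Fix an active quadrant of $\gamma$ and the corresponding quadrant of $\gamma'$. The next lemma is a version of the description of the causal automorphisms of the Minkowski plane (compare \cite{Ze}).

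\begin{lemma}\label{lem:order}
Possibly after replacing $Y$ by $-Y$, there are increasing homeomorphisms $\beta^u,\beta^s$ of $\R$, commuting with integer translations, such that $p'$ has the address $(\beta^u\xi,\beta^s\zeta)$ whenever $p$ has the address $(\xi,\zeta)$.
\end{lemma}

\begin{proof}
Rescale the coordinates so that some mark $o$ and its image $o'$ have the address $(0,0)$. On every other homoclinic orbit of the quadrant, exactly one mark $p$ has an address in $(0,1)^2$. It is characterized by $o\prec p$ and $o\not\prec p+1$. Among these marks, $\prec$ is the coordinatewise order. So we have an order isomorphism between two dense subsets of the open unit square.

Give an incomparable pair $(p,q)$ the sign of $\xi_q-\xi_p$. This sign does not change when one point is replaced by a comparable point and the pair remains incomparable. Such moves correspond under the isomorphism. Nearby points have a nearby common upper bound, and the pairs of a given sign form a convex set. Hence any two pairs of the same sign are joined by finitely many moves. So the isomorphism either preserves all signs or reverses all of them.

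Replacing $Y$ by $-Y$ exchanges the two coordinates and does not change linking numbers or actions. We may therefore assume that all signs are preserved. Now $\xi_p<\xi_q$ holds exactly when $p\prec q$ or $(p,q)$ is a positive incomparable pair. Thus the order of the first coordinates is preserved, and likewise that of the second. By density we obtain two increasing homeomorphisms of $[0,1]$, which we extend periodically.
\end{proof}

\subsection{Common cross-sections}

\begin{lemma}\label{lem:positive}
If $z$ is a positive cycle of hyperbolic orbits of $X$ that does not contain $\gamma$, then $bz$ is positive.
\end{lemma}

\begin{proof}
For measures on periodic orbits or on boundary tori, Lemma \ref{lem:type} gives $\lk(bz,bc)=\lk(z,c)>0$. Let $\nu$ be any other ergodic measure of $Y$. By Lemma \ref{lem:cycles}, choose a positive cycle $z'$ for $Y$ that avoids $\gamma'$ and has coprime coefficients. Let $\Sigma'$ be its cross-section and $g'$ the return map.

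Let $p$ range over the marks of our quadrant with an address in a fixed fundamental square. By Lemma \ref{lem:order}, the addresses of the $p'$ are bounded as well. The loop $\hat p$ consists of an orbit segment, of some length $t$, and of bounded paths near $\gamma$. Positivity gives $\lk(z,\hat p)\ge\delta t-O(1)$ for some $\delta>0$, while $\lk(b^{-1}z',\hat p)=O(t+1)$. By \eqref{eq:marks} there is $\delta'>0$ with
\begin{equation}\label{eq:compare}
\lk(bz,\hat p')\ge\delta'\lk(z',\hat p')-O(1).
\end{equation}

Choose a closed disk $R\subset\Sigma'$, bounded by a polygon in the two branches, that misses $\gamma'\cup|bz|$ and whose interior has positive transverse $\nu$-measure. Let $y\in\Int R$ be a typical point with $g'^n(y)\in\Int R$, where $n$ is large. Let $V$ be the component of $\Int R\cap g'^{-n}(\Int R)$ containing $y$. The images under $g'^n$ of the stable sides of $R$, and under $g'^{-n}$ of its unstable sides, are close to $\gamma'$ and miss $R$. So $\partial V$ lies in the unstable sides of $R$ and the stable sides of $g'^{-n}(R)$. Disjoint arcs do not separate, so some point $y_1\in\partial V$ lies on sides of both kinds.

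The orbit of $y_1$ is homoclinic. Its segment from $y_1$ to $g'^n(y_1)$ differs from a loop $\hat p'$ as above by bounded paths in the branches. By \eqref{eq:compare}, $\Theta_{bz}$ increases along this segment by at least $\delta'n-O(1)$. The increment along the segment from $y$ differs from this by $O(1)$, because $\overline V$ is connected and $\Theta_{bz}$ has a real lift on $R$. Hence the growth rate of $\nu$ is positive.
\end{proof}

Let $z$ be as in Lemma \ref{lem:positive}, with coprime coefficients. Let $\Sigma,\Sigma'$ be the cross-sections of $z$ and $bz$, with return maps $g,g'$, and put $n_\gamma=\lk(z,\gamma)$. Slide the charts at $\gamma$ and $\gamma'$ along the flows into these cross-sections. The half-axes, parametrized by $\xi$ and $\zeta$, extend to rays $r^u,r^s:\R\to\Sigma$ with
\[
g^{n_\gamma}r^u(\xi)=r^u(\xi+1),\qquad g^{n_\gamma}r^s(\zeta)=r^s(\zeta-1).
\]
The two branches meet $\Sigma$ in the union $\cG$ of the rays $g^jr^u$ and $g^jr^s$, for $0\le j<n_\gamma$. By the inclination lemma, the tails of these rays have diameter bounded below. We have $g^jr^u(\xi)=g^{j'}r^s(\zeta)$ exactly when $(\xi,\zeta)$ is an address of a mark $p$ and $j-j'=\lk(z,\hat p)$. By \eqref{eq:marks} and Lemma \ref{lem:order}, the formulas
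\[
\psi\bigl(g^jr^u(\xi)\bigr)=g'^jr'^u(\beta^u\xi),\qquad\psi\bigl(g^jr^s(\zeta)\bigr)=g'^jr'^s(\beta^s\zeta)
\]
therefore define a bijection $\psi:\cG\to\cG'$ with $\psi g=g'\psi$.

Let $\ell$ be a loop made of arcs of rays. Join each corner to the origin in two ways, by flowing back to $r^u$ or to $r^s$ and then following that ray. This shows that $\ell$ is homologous in the invariant manifolds to an alternating sum $\sum\pm\hat p^i$, and $\psi\ell$ to the corresponding sum $\sum\pm(\hat p^i)'$. In particular,
\begin{equation}\label{eq:loops}
\lk(\psi\ell,bc)=\lk(\ell,c)\qquad\text{for all }c\ne\gamma .
\end{equation}

\begin{prop}\label{prop:conj}
The map $\psi$ extends to a homeomorphism $\Sigma\to\Sigma'$ that conjugates $g$ to $g'$ and takes $c\cap\Sigma$ to $bc\cap\Sigma'$ for each periodic orbit $c$ not in $|z|$.
\end{prop}

\begin{proof}
\textbf{Step 1: Extension to the closed surfaces.} By a graph we mean a finite union of compact arcs of rays. Every graph lies in a connected one. To see this, join two of its points by a path in $\Sigma$, and take a minimal cover of the path by small polygonal disks. Overlapping disks that are not nested have intersecting boundaries, so the union of the boundaries is connected. The rays through the two points leave the disks, so they meet this union.

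By Lemma \ref{lem:quadrant}, for each $\delta>0$ there is therefore a connected graph $\Gamma$ such that all faces of $\Gamma$ in $\hat\Sigma$ and of $\psi\Gamma$ in $\hat\Sigma'$ have diameter less than $\delta$. For small $\delta$ these faces are open disks. By Lemmas \ref{lem:type} and \ref{lem:marks}, the multipliers of $p_n$ and $p'_n$ have the same sign. So, for a suitable orientation of $\hat\Sigma'$, the map $\psi$ preserves the sign of every crossing. It then preserves the cyclic order of the edges at each vertex of $\Gamma$. Hence $\psi|_\Gamma$ extends to an orientation-preserving homeomorphism $\psi_\Gamma:\hat\Sigma\to\hat\Sigma'$.

If $\Gamma\subset\Gamma_1$, then $\psi_\Gamma$ and $\psi_{\Gamma_1}$ take each face of $\Gamma$ to the same face of $\psi\Gamma$. So these maps are $\delta$-close, and so are their inverses. Along an exhaustion of $\cG$ they converge to a homeomorphism extending $\psi$. It conjugates the return maps, since $\cG$ is dense.

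\step{Step 2: Periodic orbits and punctures.} By continuity, $\psi$ takes $\gamma\cap\Sigma$ to $\gamma'\cap\Sigma'$. Let $c$ be another periodic orbit not in $|z|$, and let $y'\in bc\cap\Sigma'$. Let $R'$ be a small polygonal disk about $y'$, and put $\ell=\psi^{-1}(\partial R')$. By \eqref{eq:loops}, $\lk(\ell,c)=1$.

Suppose that $\psi^{-1}(y')$ is a puncture, asymptotic to $c_0\subset|z|$. Then $\ell$ is homologous near $c_0$ to a multiple $m\,c_0$, and $m\ne0$. Choose $c_1\notin\{c,c_0,\gamma\}$ linked with $c_0$, and take $R'$ so small that it misses $bc_1$. Then $0=\lk(\partial R',bc_1)=m\lk(c_0,c_1)$, a contradiction.

So $\psi^{-1}(y')\in\Sigma$, and $c$ meets arbitrarily small disks about this point. Hence $\psi^{-1}(y')\in c$. By symmetry, $\psi(c\cap\Sigma)=bc\cap\Sigma'$. A point that corresponds to a puncture is periodic, so it cannot lie in $\Sigma$ or in $\Sigma'$.
\end{proof}

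\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:cycles}, choose two cycles $z_1,z_2$ as above with disjoint supports. Suspending the conjugacies of Proposition \ref{prop:conj} gives orbit equivalences
\[
\Psi_i:M\setminus|z_i|\longrightarrow M'\setminus|bz_i|
\]
that induce $b$ on periodic orbits. Let $M_0=M\setminus(|z_1|\cup|z_2|)$, and let $W$ be the union of the two branches.

\step{Step 1: The two equivalences differ by a time shift.} On the orbits in $W$, both $\Psi_1$ and $\Psi_2$ induce the map given by $\beta^u$ and $\beta^s$. So there is a unique function $\tau$ on $W$ with $\Psi_2(p)=\phi_Y^{\tau(p)}\Psi_1(p)$. It is continuous in the intrinsic topology of each branch.

Let $\Theta'$ be the map of Lemma \ref{lem:section} for $bz_1$. The difference $\Delta=\Theta'\Psi_2-\Theta'\Psi_1$ is a continuous map $M_0\to\R/\Z$. On $W$ it has a real lift $\tilde\Delta$, namely the increment of $\Theta'$ during the time $\tau$. Every point of $M_0$ has small neighborhoods that are flow boxes over polygonal disks. In such a box, any point of $W$ is joined to the polygon by a path in its branch, because no tail of a ray is small. Therefore $\tilde\Delta$ agrees in the box with a continuous lift of $\Delta$.

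It follows that $\tilde\Delta$ extends continuously to $M_0$. So does $\tau$, since $\Theta'$ increases along the orbits at a rate bounded below. By density, $\Psi_2=\phi_Y^\tau\Psi_1$ on $M_0$.

\step{Step 2: Gluing.} Let $\chi:M\to[0,1]$ be continuous, equal to $0$ near $|z_2|$ and to $1$ near $|z_1|$. The map $\Psi=\phi_Y^{\chi\tau}\Psi_1$ equals $\Psi_1$ near $|z_2|$ and $\Psi_2$ near $|z_1|$, so it extends continuously to $M$. It induces a bijection on orbits and has degree one on periodic orbits. We have $\Psi\phi_X^t(p)=\phi_Y^{a(p,t)}\Psi(p)$ for a continuous cocycle $a$.

A forward orbit either returns at arbitrarily large times to a compact subset of $M_0$, or eventually stays where $\Psi$ equals one of the $\Psi_i$. In both cases $\sup_{t\ge0}a(p,t)=\infty$. By compactness, $a(\cdot,T)>0$ for some $T$. We now use the usual averaging trick and put
\[
h(p)=\phi_Y^{s(p)}\Psi(p),\qquad s(p)=\frac1T\int_0^Ta(p,t)\,dt .
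\]
Along the orbits, $h$ has speed $a(p,T)/T>0$. So it maps each orbit bijectively onto an orbit. It is thus a continuous bijection, and hence an orbit equivalence, inducing $b$. It preserves a non-zero linking number, so it preserves orientation. This proves (1).

\step{Step 3: Flux.} Assume that $b$ preserves actions. The form $d\alpha$ vanishes on invariant manifolds, and the area of $Q(p,n)$ tends to zero. So Lemma \ref{lem:formula} gives
\[
\int_{\hat p}\alpha=\lim_{n\to\infty}\bigl(\cA(p_n)-n\cA(\gamma)\bigr)=\int_{\hat p'}\alpha' .
\]
As in \eqref{eq:loops}, it follows that $\int_{\psi\ell}\alpha'=\int_\ell\alpha$ for all loops $\ell$ made of arcs of rays. By Stokes' theorem, $\psi$ preserves the area of each face of a graph that contains no puncture. The sets $\cG$ and $\cG'$ have zero area, and there are graphs with arbitrarily small faces. Hence $\psi$ preserves the area of all open sets. Off $|z_1|$, the map $h$ differs from $\Psi_1$ by a continuous time shift, so it preserves flux. This proves (2). \qed

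\section{A complete system of continuous Casimirs}\label{sec:cas}

In this section we prove Theorem \ref{thm:casimirs}. A \emph{pattern} $\pi$ consists of a number $r\ge1$, integers $l_{ij}$ for $1\le i<j\le r$, and bounded open intervals $I_i,I_i'$ with rational ends for $1\le i\le r$. There are countably many patterns. For a periodic orbit $c$ with linearized return map $P_c$, put
\[
\nu_i(c)=\min\bigl\{|\det(P_c-\mathrm{Id})|,\ \operatorname{dist}(T(c),\R\setminus I_i),\ \operatorname{dist}(\cA(c),\R\setminus I_i')\bigr\}.
\]
Define $J_\pi(X)$ to be the supremum of $\min_i\nu_i(c_i)$ over all tuples of distinct orbits $c_1,\dots,c_r\in\Per(X)$ with $\lk(c_i,c_j)=l_{ij}$. Put $J_\pi(X)=0$ if there is no such tuple. This is a Casimir.

\step{Step 1: Continuity.} An orbit with $\nu_i(c)>0$ persists under perturbation, and its period, action and return map vary continuously. So $J_\pi$ is lower semicontinuous.

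Now let $X_n\to X$, and take tuples for $X_n$ with $\min_i\nu_i\ge\varepsilon>0$. The periods are bounded, so a subsequence converges to closed orbits of $X$, possibly multiply covered, whose return maps do not have the eigenvalue $1$. Such a closed orbit has a unique continuation. If it is a multiple cover, then so is its continuation. Hence the limits are simple and distinct. They have the same linking numbers and satisfy $\min_i\nu_i\ge\varepsilon$. So $J_\pi$ is upper semicontinuous.

\step{Step 2: Completeness.} Let $X,Y\in\cR(M)$ have the same value of every $J_\pi$. By (W1), each field has finitely many orbits of period at most any given $T$, and all are non-degenerate. Use the patterns that describe these orbits of $X$, with shrinking intervals. We obtain an injection of this finite set into $\Per(Y)$ that preserves periods, actions and linking numbers. By symmetry it is a bijection onto the orbits of $Y$ of period at most $T$.

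For each $T$ there are finitely many such bijections, and they restrict to bijections for smaller $T$. K\"onig's lemma gives a bijection $b:\Per(X)\to\Per(Y)$ preserving linking numbers and actions. Theorem \ref{thm:main} completes the proof. \qed

\appendix
\section{Construction of the transversals}\label{app}

We prove Proposition \ref{prop:sections}. We cover the flow by transverse regions of bounded multiplicity, cut them into small squares, and move each square along the flow to a place where its conformal structure is far from those of its neighbors. The distance between two conformal structures on a plane with an area form is the logarithm of the norm of the identity map between them.

\step{Step 1: Constants.} Choose $a\ge\log(4A)$ such that, for all fields near $X$, segments of length at most $3$ have linear holonomy of norm less than $e^a$. Put
\[
B=800(a+1),\qquad s_0=3B+3,\qquad r_1=3e^{s_0}.
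\]
A connected set of structures with diameter greater than $B$ is not covered by $400$ balls of radius $a+1$. Let $G$ be supported in the disk of radius $r_1$, with $G(x,y)=xy$ on the disk of radius $2e^{s_0}$. By \eqref{eq:plug} there is $l\ge10$ such that a plug with this $G$, with $|\chi|\le4s_0/l$ and with $\|A_t\|\le e^{B+2}$, has $C^1$-norm less than $\eta/2$ for small $\rho$. Put $L=100\lceil4r_1+1\rceil^2\,l$ and $L^*=100L$. Divide $[0,L]$ into \emph{slots} of length $l$.

\step{Step 2: Short orbits.} After a small smooth perturbation, $X$ is Kupka--Smale. Call short its finitely many orbits of period at most $L^*$, increasing $L^*$ slightly if it is a period. Small perturbations create no further short orbits. By a plug, change the rotation angle of each elliptic short orbit to a nearby rational one with large denominator $q$. Each short orbit now has the same linear return map as a standard orbit, with $q=2$ in the hyperbolic case. The two return maps differ by the flow of a Hamiltonian vanishing to third order. Cutting this Hamiltonian off at a small radius gives a $C^1$-small plug that makes the orbit standard. We keep the name $X$.

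Choose a thin closed tube $N$ in which the short orbits are standard. Choose a smaller open tube $N_0$ such that every segment joining $N_0$ to $M\setminus\Int N$ contains a segment of length $L^*$ outside $N_0$.

\step{Step 3: Regions.} Cover $M\setminus N_0$ by finitely many flow boxes $\phi^{(-1,1)}(D_i)$. Here $D_i\subset\Int D_i^+$ are compact transversals that miss the short orbits and carry nearly isometric Darboux coordinates. We take them so small that every segment from $D_i^+$ back to itself is longer than $L^*$ and is not contained in $N$. Such a segment contains one of length $L^*$ outside $N_0$.

We define compact regions $\Sigma_i\subset\Int D_i^+$ with smooth boundary by induction, so that no orbit meets three of the boundaries. Let $R_i$ be the compact set of points $p\in D_i$ for which $\phi^{(-L,L)}(p)$ misses $\Int\Sigma_j$ for all $j<i$. Such a segment meets the earlier regions at most twice. Let $\Sigma_i$ be a neighborhood of $R_i$, so small that $\phi^{[-L/2,L/2]}(p)$ meets the earlier regions at most twice for all $p\in\Sigma_i$.

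Visits to $\Sigma=\bigcup\Sigma_i$ will be counted separately for each index. By looking at the visit of highest index, we see that a segment of length $L/2$ has at most three visits. Also, every point outside $N_0$ is within time $L+1$ of $\Int\Sigma$.

Call a segment \emph{sparse} if its interior has at most $12$ visits to $\Int\Sigma$. This is a closed condition. A sparse segment contains no segment of length $L^*$ outside $N_0$. So it visits no $D^+_i$ twice, and it lies in $N$ if it is longer than $L^*$. Counting its ends and at most two boundary visits, it has at most $20$ visits to $\Sigma$.

The structure that we give to a moved square will differ from the one it starts with by at most a constant $a_L$, depending only on $X$, $L$ and $B$. By Section \ref{ss:tools}, we can fix $T_0>L^*$ with two properties. First, segments in $N$ that are longer than $T_0$ and have ends in $\bigcup D_i^+$ have linear holonomy of norm at least $e^{a+2a_L}$. Second, the visits of any segment in $N$ to $\bigcup D_i^+$ fall in two time intervals of length $T_0$.

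By compactness, there are neighborhoods $\Sigma_i^+$ of $\Sigma_i$ in $D^+_i$, with union $\Sigma^+$, such that the following hold. Segments of length $L/2$ still have at most three visits to $\Sigma^+$. For any small enough set $U\subset\Sigma_i^+$, the sparse segments of length at most $T_0$ between $U$ and $\Sigma^+$ follow at most $40$ holonomy maps defined on $U$.

\step{Step 4: Moving the squares.} We treat the regions in order, with scales $\rho_1\gg\rho_2\gg\cdots$. Along the way we build a diffeomorphism $\Phi$, supported in disjoint flow boxes that miss $\Sigma^+$. The field $X_1$ is defined by $\iota_{X_1}\mu=\Phi_*(\iota_X\mu)$. We keep working with the orbits of $X$, and give the normal planes the \emph{current structure}, which is pulled back by $\Phi$.

Cover $\Sigma_i$ by the interiors of the \emph{cores} $p+[-\frac23\rho_i,\frac23\rho_i]^2$ of squares $Q=p+[-\rho_i,\rho_i]^2$, with $p\in\rho_i\Z^2$. We take $\rho_i$ so small that the disks of radius $r_1\rho_i$ about their centers lie in $\Sigma_i^+$. To each square we assign a time $t_Q\in[0,L]$ and the transversal $S_Q=\phi^{t_Q}(Q)$.

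A \emph{neighbor} of $Q$ is a previously treated square that overlaps $Q$, or is joined to it by a sparse segment of length at most $T_0$. There are at most $24+9\cdot40<400$ neighbors. Each neighbor $Q'$ gives a structure on part of $Q$, transported from $S_{Q'}$. For small $\rho_i$ this structure is nearly constant. We will arrange that the structure of $S_Q$ is at distance at least $a$ from all of these.

Let $J_t$, for $t\in[0,L]$, be the current structure at $\phi^t(p)$, transported back to the center $p$ of $Q$. First treat all the squares of $\Sigma_i$ for which this path has diameter greater than $B$. For them, Step 1 provides a suitable time $t_Q$.

For each remaining square, the path stays within distance $B+1$ of the coordinate structure. Consider the tube swept out during $[0,L]$ by the disk of radius $r_1\rho_i$ about $p$. Every part of $\Sigma^+$, every earlier $S_{Q'}$ and every earlier box that the tube meets comes from a visit to $\Sigma^+$ at a time in $[-L,L]$. There are at most $15$ such visits. Each involves at most $(4r_1+1)^2$ squares, and each object obstructs at most three slots. So some slot is free of all these objects.

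Let $t_Q$ be the middle of a free slot. Take a bump function $\sigma$ on the slot, equal to $1$ near $t_Q$, with $|\sigma'|\le4/l$. In the plug coordinates put
\[
\Phi(q,t)=\bigl(\varphi^{s\sigma(t)}(q),\,t\bigr),
\]
where $\varphi$ is the Hamiltonian flow of $G_{\rho_i}$ and $s\in[0,s_0]$. This inserts a plug with $\chi=s\sigma'$, so its $C^1$-norm is less than $\eta/2$. On $S_Q$ the map $\Phi$ is linear, with eigenvalues $e^{\pm s}$. As $s$ varies, the new structure of $S_Q$ describes a path of diameter at least $s_0-2(B+1)>B$. So a suitable $s$ exists. The structures of the earlier $S_{Q'}$ are unchanged.

\step{Step 5: Verification.} Let the $S_j$ be the images under $\Phi$ of the $S_Q$, and let the $C_j$ be the images of their cores. Replace $N$ by $\Phi(N)$. The map $\Phi$ is $C^0$-close to the identity, takes orbits of $X$ to orbits of $X_1$, and changes lengths by a factor close to $1$. The structure on each $S_Q$ is nearly constant, so a linear change of coordinates gives the required Darboux coordinates.

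Every visit to $\Sigma$ is followed within time $L$ by a visit to $\Int C$. Take a direct segment from $S_Q$ to $S_{Q'}$, and move its ends back to $Q$ and $Q'$. The resulting segment visits $\Sigma$ only within time $L$ of its ends, so it is sparse. If its length is at most $T_0$, then one of $Q,Q'$ is a neighbor of the other. Otherwise it lies in $N$ and the choice of $T_0$ applies. In both cases the direct segment has holonomy of norm at least $e^a$. The same argument shows that the $S_j$ are disjoint. By the choice of $a$, this proves (a).

The visits of a direct segment to $S$ come from visits to $\Sigma^+$ that are pairwise joined by sparse segments. These fall in at most two time intervals of length $T_0$, so there are at most $82$ of them. Each lies in at most nine squares. This proves (b) with $k=800$.

A segment that misses $\Int C$ is sparse, which gives (c) with $L_0=2L^*$. Finally, a segment of length $L^*$ starting outside $\Int N$ misses $N_0$. It therefore meets $\Int C$ at least nine times. It meets no $S_j$ twice, because returns to $D_i^+$ take longer than $L^*$. This proves (d). \qed

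\begin{thebibliography}{99}

\bibitem{Ar} V. I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5 (1986), 327--345.

\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{ACC} A. Artigue, B. Carvalho and J. Cueto, \emph{$C^1$-generic continuum-wise expansive surface diffeomorphisms}, arXiv:2603.12909.

\bibitem{BFM} T. Barthelm\'e, S. Frankel and K. Mann, \emph{Orbit equivalences of pseudo-Anosov flows}, arXiv:2211.10505.

\bibitem{Be} M. Bessa, \emph{A generic incompressible flow is topological mixing}, C. R. Math. Acad. Sci. Paris 346 (2008), 1169--1174.

\bibitem{BFRV} M. Bessa, C. Ferreira, J. Rocha and P. Varandas, \emph{Generic Hamiltonian dynamics}, arXiv:1203.3849.

\bibitem{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

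\bibitem{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. IH\'ES 109 (2009), 185--244.

\bibitem{CCT} R. Cardona, J. Chaidez and F. Torres de Lizaur, \emph{On dynamical invariants of coadjoint orbits of 3D volume-preserving diffeomorphisms}, arXiv:2510.12606.

\bibitem{CS} S. Coles and R. Sharp, \emph{Helicity, linking and the distribution of null-homologous periodic orbits for Anosov flows}, arXiv:2109.02985.

\bibitem{Co} G. Contreras, \emph{Average linking numbers of closed orbits of hyperbolic flows}, J. London Math. Soc. 51 (1995), 614--624.

\bibitem{ES} O. Edtmair and S. Seyfaddini, \emph{A universal extension of helicity to topological flows}, arXiv:2508.10609.

\bibitem{EPT} A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, \emph{Helicity is the only integral invariant of volume-preserving transformations}, Proc. Natl. Acad. Sci. USA 113 (2016), 2035--2040.

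\bibitem{FW} M. Foreman and B. Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. 6 (2004), 277--292.

\bibitem{Fr1} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982), 353--371.

\bibitem{Fr2} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem{Ka} H. Kato, \emph{Continuum-wise expansive homeomorphisms}, Canad. J. Math. 45 (1993), 576--598.

\bibitem{KPY} B. Khesin, D. Peralta-Salas and C. Yang, \emph{The helicity uniqueness conjecture in 3D hydrodynamics}, Trans. Amer. Math. Soc. 375 (2022), 909--924.

\bibitem{Ku} E. A. Kudryavtseva, \emph{Helicity is the only invariant of incompressible flows whose derivative is continuous in the $C^1$ topology}, Math. Notes 99 (2016), 611--615.

\bibitem{Ma} T. Marty, \emph{Skewed Anosov flows are orbit equivalent to Reeb-Anosov flows in dimension 3}, arXiv:2301.00842.

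\bibitem{Mo} J. Moser, \emph{Stable and Random Motions in Dynamical Systems}, Princeton University Press, 1973.

\bibitem{Ro} R. C. Robinson, \emph{Generic properties of conservative systems I, II}, Amer. J. Math. 92 (1970), 562--603 and 897--906.

\bibitem{Sc} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957), 270--284.

\bibitem{WX} L. Wen and Z. Xia, \emph{$C^1$ connecting lemmas}, Trans. Amer. Math. Soc. 352 (2000), 5213--5230.

\bibitem{Ze} E. C. Zeeman, \emph{Causality implies the Lorentz group}, J. Math. Phys. 5 (1964), 490--493.

\bibitem{Zu} C. Zuppa, \emph{R\'egularisation $C^\infty$ des champs vectoriels qui pr\'eservent l'\'el\'ement de volume}, Bol. Soc. Brasil. Mat. 10 (1979), 51--56.

\end{thebibliography}

\end{document}
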